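\documentclass[11pt]{article}
\usepackage[margin=1.05in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem*{examples}{Examples}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cM}{\mathcal M}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\1}{\mathbf 1}
\newcommand{\dd}{\,\mathrm d}

\title{Freidlin--Wentzell theory for stochastic delay equations with non-negativity constraints driven by fractional Brownian motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We describe the behaviour over exponentially long times of delay equations with normal reflection perturbed by a small fractional Brownian motion. We prove Kramers' law for hitting times. We also prove large deviation principles, with rate functions given by minimal spanning trees, for the stationary laws and for the mean occupation measures on every exponential time scale. The noise may be multiplicative if the Hurst parameter satisfies $H>1/2$, and it is additive if $H\le1/2$. Equations without delay or reflection are included. The memory of the noise changes the classical picture: a gradient system can concentrate in its shallower well and, for $H<1/2$, it can cross a barrier exponentially long before it abandons its well.
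\end{abstract}

\section{Introduction}

We study a delay equation with normal reflection, perturbed by a small fractional noise:
\begin{equation}\label{eq}
X(t)=\eta(0)+\int_0^t b(X_s)\dd s+\eps\int_0^t\sigma(X_s)\dd B(s)+Y(t),\quad t\ge0,\qquad X_0=\eta.
\end{equation}
Here $r>0$ is the delay, $X_s=(X(s+u))_{-r\le u\le0}$ is the segment at time $s$, and $B$ is an $m$-dimensional fractional Brownian motion with Hurst parameter $H\in(0,1)$. The process takes values in $D=\R_+^{d_0}\times\R^{d-d_0}$, with $0\le d_0\le d$. If $Z$ is the sum of the first three terms on the right, the regulator $Y$ is given by
\begin{equation}\label{reg}
Y^i(t)=\max_{0\le s\le t}(Z^i(s))^-\quad(i\le d_0),\qquad Y^i=0\quad(i>d_0).
\end{equation}
For $H>1/2$ the stochastic integral is a pathwise Young integral \cite{Y}. For $H\le1/2$ we take $\sigma$ constant.

Besal\'u and Rovira \cite{BR} introduced constrained delay equations with fractional noise and proved that they are well posed for $H>1/2$ when the diffusion coefficient depends on $X(s-r)$. For later results on existence and uniqueness under constraints, see \cite{FS,G}. The models behind these equations, taken from the work of Kinnally and Williams \cite{KW} on the Brownian case, describe rates in a network or chemical concentrations. The basic questions about them concern long times. How long does it take for a buffer to overflow? If there are several stable regimes, which one is observed at a given time, and which one prevails in the end?

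For Brownian noise these questions are answered by the theory of Freidlin and Wentzell \cite{FW}, whose exit time estimates were extended to delay equations by Lipshutz \cite{Li}. That theory rests on the strong Markov property. For fractional noise, large deviations on a fixed time interval are well understood \cite{MS,BS}, and there are concentration estimates near stable states \cite{EKN}. There is also an ergodic theory at fixed noise intensity, initiated by Hairer \cite{H} and continued in \cite{DPT,LS}, among others. Exact exponents for exit times are known when the problem reduces to the extremes of a Gaussian process, as for linear equations \cite{P} or for the queue with constant service rate \cite{ZG}. Escape from a well has been studied in physics \cite{S}. To our knowledge there is no Freidlin--Wentzell theory for non-linear equations with $H\ne1/2$, even without delay and reflection.

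We develop that theory here at the logarithmic level. Theorem \ref{main} gives the large deviations of the stationary laws, and of the mean occupation measure up to time $e^{\lambda/\eps^2}$ for every $\lambda>0$. Theorem \ref{kramers} gives the time and place at which a set is first hit. We do not treat prefactors, limit laws of hitting times, or multiplicative noise with $H\le1/2$.

The main difficulty is that the cost of a fluctuation of $B$ is not additive in time. The cheapest way of reaching a point begins in the remote past and keeps acting after the arrival, possibly undoing the transition. Thus a visit to a stable state is not a renewal, and the cost of \emph{reaching} a state must be distinguished from the cost of \emph{settling} there. Proposition \ref{effects} shows that the memory has visible effects already in dimension one.

We use as renewal times those at which the solution is near a limit set and the predicted future of the noise is small. This idea comes from the admissibility condition in \cite{H}. The transition probabilities between such times are identified by a concentration-compactness argument, in the spirit of Lions \cite{Lio}, combined with the feedback used to couple delay equations in \cite{HMS,KW}. The tree formula of \cite{FW} is then obtained from a balance of probability fluxes, which needs no Markov property.

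Section \ref{s2} contains the hypotheses and the results. Section \ref{s3} collects estimates for the noise and for the solutions. In Section \ref{s4} we study the deterministic control problem, and in Section \ref{s5} we prove the theorems. The Appendix contains a lemma on trees and the proof of Proposition \ref{effects}.

\section{Main results}\label{s2}

Fix $\alpha\in(0,H)$, with $\alpha>1/2$ if $H>1/2$. For a function $f$ on an interval $J$, set
\[
[f]_J=\sup\Big\{\frac{|f(t)-f(s)|}{|t-s|^\alpha}:\ s,t\in J,\ 0<|t-s|\le1\Big\}.
\]
Let $\cC=C([-r,0];D)$, with the supremum norm $\|\cdot\|$. Put $\|x\|_\alpha=\|x\|+[x]_{[-r,0]}$. The sets $\cC_M=\{x\in\cC:\|x\|_\alpha\le M\}$ are compact. If $[w]_{[0,T]}<\infty$, a \emph{solution driven by $w$} on $[0,T]$ is a path $x$ with $[x]_{[-r,T]}<\infty$ that satisfies \eqref{eq}--\eqref{reg}, for some initial segment, with $w$ in place of $\eps B$. For $w=0$ we write $\phi_t(\zeta)$ for the segment at time $t$ of the solution starting from $\zeta\in\cC$.

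We make the following hypotheses throughout.
\begin{itemize}
\item[(H1)] The maps $b:\cC\to\R^d$ and $\sigma:\cC\to\R^{d\times m}$ are Lipschitz and $\sigma$ is bounded. If $H\le1/2$, then $\sigma$ is constant.
\item[(H2)] $\sigma\sigma^\top\ge c\,\mathrm{Id}$ for some $c>0$.
\item[(H3)] $\|\phi_t(\zeta)\|\le C(1+e^{-ct}\|\zeta\|)$ for some $C,c>0$ and all $t\ge0$, $\zeta\in\cC$.
\item[(H4)] There are disjoint compact sets $K_1,\dots,K_l\subset\cC$, each of which is the $\omega$-limit set under $\phi$ of one of its own points, such that $\liminf_{t\to\infty}\dist(\phi_t(\zeta),K)=0$ for all $\zeta\in\cC$, where $K=\bigcup_jK_j$.
\end{itemize}
Hypothesis (H4) is a version of the usual finiteness condition of \cite[Chapter 6]{FW}. The \emph{classes} $K_j$ are typically equilibria or periodic orbits, stable or not. They are invariant, and by (H3) they lie in some $\cC_M$.

Let $W$ be a two-sided Brownian motion with respect to a filtration $(\cF_t)_{t\in\R}$. We use the representation of Mandelbrot and Van Ness \cite{MVN},
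\begin{equation}\label{mvn}
B(t)-B(s)=c_H\int_\R\big((t-v)_+^{H-1/2}-(s-v)_+^{H-1/2}\big)\dd W(v).
\end{equation}
A \emph{solution} of \eqref{eq} is an adapted process whose paths are solutions driven by $\eps B$, with $\eta$ deterministic and $\|\eta\|_\alpha<\infty$. A \emph{stationary solution} is an adapted process on $\R$ that solves the equation from every starting time and is jointly stationary with the increments of $W$. Our results hold for every solution, so uniqueness plays no role. Solutions exist, for instance, when $\sigma$ is constant (by Picard iteration), and when $D=\R^d_+$ and $\sigma(x)=g(x(-r))$ \cite{BR}. Stationary solutions are then obtained from Lemma \ref{apriori} by the Krylov--Bogolyubov argument, as in \cite{H}.

For $u\in L^2(\R;\R^m)$, define $h=\cM u$, up to an additive constant, by replacing $\mathrm dW(v)$ with $u(v)\dd v$ in \eqref{mvn}. These paths are called \emph{controls}. They form the Cameron--Martin space $\cH$ of $B$, with
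\[
\|h\|_\cH=\|u\|_{L^2},\qquad I(h)=\tfrac12\|h\|_\cH^2.
\]
For $-\infty\le a\le a'\le\infty$, let $\cH[a,a']$ be the space of controls that are constant before $a$ and constant after $a'$. A control $h$ drives a unique solution starting from $\zeta$, whose segments we denote by $\phi_t(\zeta,h)$.

For $1\le i\le l$, a pair $(\zeta,h)$ is \emph{$i$-admissible} if $\zeta\in K_i$ and $h\in\cH[0,\infty]$. It is \emph{$0$-admissible} if $\zeta=\eta$ and $h\in\cH$. For $0\le i\le l$, $1\le j\le l$ and $x\in\cC$, define
\begin{align*}
V_i(x)&=\sup_{\delta>0}\ \inf\{I(h):\ \|\phi_T(\zeta,h)-x\|<\delta\},\\
V_{ij}&=\sup_{\delta>0}\ \inf\{I(h):\ \dist(\phi_T(\zeta,h),K_j)<\delta,\ h\text{ is constant after }T\},
\end{align*}
where the infima run over $T\ge0$ and $i$-admissible pairs. We write $V_i(A)=\inf_AV_i$. Thus $V_i(x)$ is the cost of reaching $x$, and $V_{ij}$ is the cost of settling in $K_j$. For $H=1/2$ the restrictions on the support of the controls make no difference.

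Let $E$ be a finite set of vertices, with a cost $V_{ij}$ attached to each directed edge. Denote by $G_j$ the least total cost of a spanning tree of $E$ whose edges are all directed towards the root $j$, and set
\[
S_E(x)=\min_{j\in E}\big(G_j+V_j(x)\big)-\min_{j\in E}G_j .
\]

\begin{theorem}\label{main}
Assume \textup{(H1)--(H4)}. As $\eps\to0$, each of the following families satisfies the large deviation principle on $\cC$ with speed $\eps^{-2}$ and good rate function $S_E$.
\begin{enumerate}
\item The laws of $X_0$ for any family of stationary solutions. Here $E=\{1,\dots,l\}$.
\item For any $\lambda>0$ and any solutions starting from $\eta$, the measures
\[
\mu^\eps=\frac1{t_\eps}\int_0^{t_\eps}\PP(X_t\in\cdot\,)\dd t,\qquad t_\eps=e^{\lambda/\eps^2}.
\]
Here $E=\{0,1,\dots,l\}$, and we set $V_{j0}=\lambda$ for $1\le j\le l$.
\end{enumerate}
\end{theorem}

In particular, the proportion of $[0,t_\eps]$ spent outside any neighbourhood of $\{S_E=0\}$ tends to zero in probability. This identifies the metastable states on every exponential time scale. The numbers $G_j$ are those of a Markov chain with jump rates $e^{-V_{ij}/\eps^2}$.

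For $i\ge1$, let $\Delta_i=\min\{V_{ij}:j\ge1,\ j\ne i\}$, with $\Delta_1=\infty$ if $l=1$.

\begin{theorem}\label{kramers}
Assume \textup{(H1)--(H4)}, and suppose that $\dist(\phi_t(\eta),K_i)\to0$ as $t\to\infty$.
\begin{enumerate}
\item Let $A\subset\cC$ be closed and disjoint from $\{\phi_t(\eta):t\ge0\}$. Set $\tau=\inf\{t:X_t\in A\}$, $v_-=V_i(A)$ and $v_+=V_i(A^\circ)$. Suppose that $v_+<\Delta_i$, or that $v_+<\infty$ and $K_j\subset A^\circ$ for all $j\ne i$. Then, for every $\gamma>0$,
\[
\lim_{\eps\to0}\PP\big(v_--\gamma\le\eps^2\log\tau\le v_++\gamma\big)=1.
\]
Moreover, $\PP(\tau<\infty,\ X_\tau\in F)\to0$ for every closed set $F$ with $V_i(F)>v_+$.
\item If $0<\lambda<\Delta_i$ and $F$ is closed with $V_i(F)>0$, the proportion of $[0,e^{\lambda/\eps^2}]$ during which $X_t\in F$ tends to zero in probability.
\end{enumerate}
\end{theorem}

If $A=\{\psi\ge a\}$ with $\psi$ continuous, monotonicity shows that $v_-=v_+$ for all but countably many $a$. In that case $\eps^2\log\tau\to V_i(A)$, which is Kramers' law.

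For Brownian noise, the stationary law of a gradient system concentrates in the deepest well, and crossing the top of a barrier takes as long, on the logarithmic scale, as abandoning the well. Both facts can fail for fractional noise.

\begin{proposition}\label{effects}
Let $D=\R$, $\sigma=1$ and $b(x)=-U'(x(0))$.
\begin{enumerate}
\item For every $H\ne1/2$ there is a double-well potential $U$ whose stationary laws converge to the Dirac mass at the bottom of the strictly shallower well.
\item For every $H<1/2$ there are a double-well potential $U$, with left well $K_1$, and a level $a$ strictly to the right of the top of the barrier, such that $V_1(\{x:x(0)>a\})<\Delta_1$.
\end{enumerate}
\end{proposition}

In the second case, take $\lambda$ strictly between the two costs. By Theorem \ref{kramers}, a solution started in $K_1$ crosses the barrier before time $e^{\lambda/\eps^2}$, and yet it spends almost all of that time near $K_1$.

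\begin{examples}
Let $\sigma$ satisfy (H1) and (H2). For instance, when $H>1/2$, one may take $\sigma(x)=g(x(-r))$ with $g$ bounded, Lipschitz and uniformly elliptic.

(a) Let $b(x)=-\nabla U(x(0))$, with $\nabla U$ Lipschitz and $\langle\nabla U(y),y\rangle\ge c|y|^2-C$. If the constrained flow has finitely many equilibria, then (H3) and (H4) hold, because $U$ is a strict Lyapunov function.

(b) Let $D=\R_+$ and $b(x)=-x(0)+f(x(-r))$, where $f$ is positive, bounded and $C^1$, with a bounded derivative that never vanishes. If there are finitely many equilibria and periodic orbits, (H4) follows from the Poincar\'e--Bendixson theorem of \cite{MPS}.

(c) Let $D=\R_+$, $\sigma=1$, $b(x)=-c-(x(0)-a-1)^+$ and $A=\{x(0)\ge a\}$. Then
\[
v_-=v_+=\inf_{t>0}\frac{(a+ct)^2}{2t^{2H}}=\frac{c^{2H}a^{2-2H}}{2H^{2H}(1-H)^{2-2H}},
\]
which, after scaling, is the overflow exponent of \cite{ZG}.
\end{examples}

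\section{Preliminaries}\label{s3}

The constants $C,c>0$ may change from line to line, and never depend on $\eps$.

\subsection{Controls}

We write $\theta_th=h(t+\cdot)$. For $h=\cM u$ we also set
\[
h_{\le n}=\cM(u\1_{(-\infty,n]}),\qquad h^{[a,a']}(t)=h((t\vee a)\wedge a').
\]
The control $h_{\le n}$ has the same increments as $h$ up to time $n$. We shall use the following properties.

\smallskip
(C1) By Cauchy--Schwarz, $|h(t)-h(s)|\le\|h\|_\cH|t-s|^H$. Hence $[h]_\R\le\|h\|_\cH$, and weak convergence in $\cH$ implies convergence in $[\cdot]_J$ for bounded $J$. The shifts $\theta_t$ are unitary and tend weakly to zero as $|t|\to\infty$. In particular $[h]_{[t,t+1]}\to0$ as $|t|\to\infty$.

\smallskip
(C2) Up to a constant, $\dot h$ is the left-sided fractional integral of $u$ of order $H-1/2$ (see \cite{SKM}). For $H>1/2$, the Hardy--Littlewood inequality gives $\|\dot h\|_{L^{1/(1-H)}}\le C\|h\|_\cH$. For every $H$,
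\begin{equation}\label{fourier}
\|h\|_\cH^2=C\int_\R|\omega|^{2H-1}\,|\widehat{\dot h}(\omega)|^2\dd\omega ,
\end{equation}
and the controls with $\dot h\in C_c^\infty$ are dense.

\smallskip
(C3) We have $h^{[a,a']}\in\cH$, and $h^{[a,a']}\to h$ in $\cH$ as $a\to-\infty$ and $a'\to\infty$. Indeed, multiplication by the indicator of a half-line acts on the Fourier side through the Hilbert transform. This is bounded on $L^2(|\omega|^{2H-1}\mathrm d\omega)$ because $|2H-1|<1$ \cite{HMW}. The truncations are therefore uniformly bounded, and we conclude by density.

\smallskip
(C4) A control $\cM u$ belongs to $\cH[0,\infty]$ if and only if $u=0$ on $(-\infty,0]$. One implication is clear. For the other, if $\dot h\in C_c^\infty(0,\infty)$, then $u$ is a multiple of the left-sided fractional integral of $\dot h$ of order $1/2-H$, and it vanishes on $(-\infty,0]$. Such controls are dense in $\cH[0,\infty]$ by (C3) and mollification.

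\smallskip
(C5) Set $\vartheta=1-1/(2\alpha)$ if $H>1/2$, and $\vartheta=1$ otherwise. If $\dot g=f$ vanishes outside an interval $J$ of length at most one, then
\[
\|g\|_\cH\le C\|f\|_\infty^{\vartheta}\,(\|f\|_\infty+[f]_J)^{1-\vartheta}.
\]
For $H\le1/2$ this follows from \eqref{fourier}, using $\|f\|_{L^1}$ for $|\omega|\le1$ and $\|f\|_{L^2}$ for $|\omega|>1$. For $H>1/2$, \eqref{fourier} is a multiple of $\int\|f(\cdot+v)-f\|^2_{L^2}|v|^{-2H}\dd v$. We have $\|f(\cdot+v)-f\|^2_{L^2}\le C\|f\|^2_{C^{1/2}(J)}\min(|v|,1)$, and it remains to interpolate the $C^{1/2}$ norm.

\smallskip
(C6) For $L\ge1$,
\[
[h_{\le n}]_{[n-1,\infty)}\le\|u\|_{L^2(n-1-L,n)}+CL^{H-1}\|u\|_{L^2}.
\]
The first term comes from (C1). For the second, the part of $u$ before $n-1-L$ contributes to the derivative through the kernel $C(t-v)^{H-3/2}$, and we apply Cauchy--Schwarz.

\subsection{Gaussian estimates}

Let $B_{(a,n]}$ be defined by restricting the integral in \eqref{mvn} to $(a,n]$, and write $B_{\le n}=B_{(-\infty,n]}$. Up to time $n$, the process $B_{\le n}$ has the increments of $B$. After time $n$, it is the prediction of $B$ given $\cF_n$. For $a\in\{-\infty,0\}$, an integer $k\ge1$ and $u\in L^2(a,k)$, set
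\[
N_{a,k}(u)=\max_{1\le n\le k}\big[\eps B_{(a,n]}-(\cM u)_{\le n}\big]_{[0,\infty)}.
\]

\begin{lemma}\label{gauss}
Fix $a$, $k$ and $s,\delta>0$. For $\eps$ small enough, the following hold.
\begin{enumerate}
\item With probability at least $1-e^{-s/\eps^2}$, there is $u\in L^2(a,k)$ with $I(\cM u)\le s$ and $N_{a,k}(u)\le\delta$.
\item For every $u\in L^2(a,k)$, $\PP(N_{a,k}(u)\le\delta)\ge\frac12e^{-I(\cM u)/\eps^2}$.
\end{enumerate}
If $a=0$, both statements hold conditionally on $\cF_0$.
\end{lemma}

\begin{proof}
The increments of $B_{(a,n]}$ have variance at most $|t-t'|^{2H}$. On $[n+j,n+j+1]$, with $j\ge1$, their variance is at most $Cj^{2H-2}|t-t'|^2$. Kolmogorov's criterion gives $\E[B_{(a,n]}]_{[n+j,n+j+1]}^p\le C_pj^{p(H-1)}$, which is summable for large $p$. Thus $\max_n[B_{(a,n]}]_{[0,\infty)}$ is almost surely finite, and the symmetric event $\{N_{a,k}(0)\le\delta\}$ has probability at least $1/2$ for small $\eps$.

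The Cameron--Martin unit ball of the Gaussian vector $(B_{(a,n]})_{n\le k}$ is the image of the unit ball of $L^2(a,k)$. By Borell's inequality \cite{Bo}, the enlargement of a set of measure at least $1/2$ by the Cameron--Martin ball of radius $\rho$ has inner measure at least $1-e^{-\rho^2/2}$. Taking $\rho=\sqrt{2s}/\eps$ gives the first claim. The second follows from the Cameron--Martin formula, symmetry and Jensen's inequality. Finally, $B_{(0,n]}$ is independent of $\cF_0$.
\end{proof}

\subsection{Estimates for the solutions}

Formula \eqref{reg} shows that the map $z\mapsto z+y$, where $y$ is the regulator of $z$, is Lipschitz for the supremum norm. It also shows that the oscillation of $z+y$ on any interval is at most $C$ times that of $z$.

\begin{lemma}\label{apriori}
There are constants $C_0,c,p>0$ such that every solution $x$ driven by a path $w$ satisfies
\begin{equation}\label{ap}
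\|x_t\|_\alpha\le C_0\Big(1+e^{-ct}\|x_0\|_\alpha+\sum_{0\le k<t}e^{-c(t-k)}[w]^p_{[k,k+1]\cap[0,t]}\Big).
\end{equation}
\end{lemma}

\begin{proof}
Fix an integer $T>r$. Let $\Gamma=\int_0^\cdot\sigma(x_s)\dd w(s)$, and write $[\cdot]$ for $[\cdot]_{[0,T]}$. By Gronwall's lemma and the oscillation bound,
\[
\sup_{t\le T}\|x_t-\phi_t(x_0)\|\le C_T[\Gamma],\qquad [x]_{[-r,T]}\le C_T(1+\|x_0\|_\alpha+[\Gamma]).
\]
Suppose that $H>1/2$. As $\sigma$ is bounded and Lipschitz, the map $s\mapsto\sigma(x_s)$ has $C^{1/2}$ norm at most $C_T(1+[x]_{[-r,T]})^{1/(2\alpha)}$. Young's estimate then gives
\[
[\Gamma]\le C_T[w](1+\|x_0\|_\alpha+[\Gamma])^{1/(2\alpha)}.
\]
The exponent is less than one. Hence there is $p\ge1$ such that, for each $\kappa>0$,
\[
[\Gamma]\le\kappa(1+\|x_0\|_\alpha)+C_{\kappa,T}[w]^p.
\]
This is also true when $\sigma$ is constant.

It follows that $\|x_t\|_\alpha\le C_T(1+\|x_0\|_\alpha+[w]_{[0,t]}^p)$ for $t\le T$. Moreover, by (H3),
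\[
\|x_T\|_\alpha\le C\Big(1+\sup_{T-r\le t\le T}\|x_t\|+[\Gamma]\Big)\le C(1+e^{-cT}\|x_0\|)+C_T[\Gamma],
\]
where $C$ does not depend on $T$. Taking $T$ large and then $\kappa$ small, we obtain $\|x_T\|_\alpha\le\frac12\|x_0\|_\alpha+C(1+[w]^p)$. Iteration gives \eqref{ap}.
\end{proof}

In particular, if $x_0\in\cC_M$ and $[w]_{[0,T]}\le M$, then all the segments of $x$ lie in a set $\cC_{M'}$ that does not depend on $T$. We shall use this repeatedly. Set $M_0=2C_0$.

\begin{lemma}\label{cont}
For $h\in\cH$ and $\zeta\in\cC_M$, there is a unique solution $\phi(\zeta,h)$. Let $x^n$ be solutions on $[0,T]$ driven by $w_n$, with $x_0^n\in\cC_M$, $x^n_0\to\zeta$ and $[w_n-h]_{[0,T]}\to0$. Then $x^n_t\to\phi_t(\zeta,h)$ uniformly on $[0,T]$.
\end{lemma}

\begin{proof}
Either $\sigma$ is constant or $\dot h$ is locally integrable, so Picard iteration in the supremum norm gives existence and uniqueness. The paths $x^n$ are bounded in $C^\alpha$, and every subsequence has a uniformly convergent subsequence. Along it, when $H>1/2$, the integrands $\sigma(x^n_s)$ converge in $C^{1/2}$ by interpolation, so the Young integrals converge. The limit is thus the solution driven by $h$.
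\end{proof}

\begin{lemma}\label{visit}
Given $M,\gamma>0$, there are an integer $L$ and $\delta>0$ with the following property. If $x$ is driven by $w$, with $x_0\in\cC_M$ and $[w]_{[k-1,k]}\le\delta$ for $1\le k\le L$, then $x_k\in\cC_{M_0}$ and $\dist(x_k,K)<\gamma$ for some integer $1\le k\le L$.
\end{lemma}

\begin{proof}
By \eqref{ap}, there is $L_0$ such that $x_k\in\cC_{M_0}$ for $L_0\le k\le L$, provided $\delta$ is small. Suppose that the claim fails for $L=n$ and $\delta=1/n$, for every $n$. Lemma \ref{cont} then gives $\zeta$ with $\dist(\phi_k(\zeta),K)\ge\gamma$ for all integers $k\ge L_0$. Since $K$ is compact and invariant, this contradicts (H4).
\end{proof}

\section{Deterministic controlled equations}\label{s4}

We first show that one trajectory can follow another for an arbitrarily long time, at a cost that depends only on the initial distance.

\begin{lemma}\label{track}
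Let $\zeta,\zeta'\in\cC_M$, $\|h\|_\cH\le M$ and $T\in[0,\infty]$. There is $g\in\cH[0,T]$ such that
\[
\|g\|_\cH\le C_M\|\zeta'-\zeta\|^\vartheta,\qquad
\|\phi_t(\zeta',h+g)-\phi_t(\zeta,h)\|\le2e^{r-t}\|\zeta'-\zeta\|\quad(t\le T).
\]
\end{lemma}

\begin{proof}
Let $x$ be the solution driven by $h$ from $\zeta$. Let $x'$ solve the same reflected equation from $\zeta'$, with the additional drift $-\Lambda(x'(t)-x(t))$. It exists by Picard iteration. Set $\xi=x'-x$, which has locally finite variation on $[0,\infty)$. The regulators satisfy $\langle\xi,\mathrm dy'-\mathrm dy\rangle\le0$. Therefore
\[
\tfrac12\dd|\xi(t)|^2\le\big(-\Lambda|\xi(t)|^2+f(t)\,|\xi(t)|\,\|\xi_t\|\big)\dd t,
\]
where $f=C(1+|\dot h|)$ if $H>1/2$ and $f=C$ otherwise. It follows that
\[
|\xi(t)|\le e^{-\Lambda t}|\xi(0)|+\int_0^te^{-\Lambda(t-s)}f(s)\|\xi_s\|\dd s.
\]
By (C2) and H\"older's inequality, we can choose $\Lambda>1$, depending only on $M$, so that
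\[
\sup_{t\ge0}\int_0^te^{-(\Lambda-1)(t-s)}f(s)\dd s\le\tfrac12e^{-r}.
\]
Then $\beta(t)=\sup_{-r\le s\le t}e^s|\xi(s)|$ satisfies $\beta(t)\le\|\xi_0\|+\beta(t)/2$. Hence $\|\xi_t\|\le2e^{r-t}\|\xi_0\|$.

The matrix $\sigma^\dagger=\sigma^\top(\sigma\sigma^\top)^{-1}$ is bounded and Lipschitz by (H1) and (H2). Set
\[
\dot g(t)=-\Lambda\,\sigma^\dagger(x'_t)\,\xi(t)\,\1_{[0,T]}(t).
\]
Then $x'$ is driven by $h+g$ on $[0,T]$. On $[k,k+1]\cap[0,T]$, the function $\dot g$ is bounded by $Ce^{-k}\|\xi_0\|$. By Lemma \ref{apriori}, its $\alpha$-H\"older norm there is bounded uniformly in $k$. Applying (C5) on these intervals and summing over $k$ completes the proof.
\end{proof}

\begin{lemma}\label{glue}
Let $0\le i\le l$ and $1\le j,k\le l$.
\begin{enumerate}
\item $V_{ij}<\infty$, and $V_i$ has compact sublevel sets.
\item Let $i\ge1$, $\zeta_n\in\cC_M$ with $\dist(\zeta_n,K_i)\to0$, and $h_n\in\cH[0,\infty]$ with $\limsup I(h_n)\le s$. If $\phi_{T_n}(\zeta_n,h_n)\to x$, then $V_i(x)\le s$. If $h_n\in\cH[0,T_n]$ and $\dist(\phi_{T_n}(\zeta_n,h_n),K_j)\to0$, then $V_{ij}\le s$.
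\item $V_{ik}\le V_{ij}+V_{jk}$ and $V_i(x)\le V_{ij}+V_j(x)$.
\item Fix $\gamma>0$ and any $\zeta\in K_i$ (or $\zeta=\eta$ if $i=0$). There is an $i$-admissible pair $(\zeta,h)$ with $I(h)\le V_{ij}+\gamma$ and $\dist(\phi_t(\zeta,h),K_j)\to0$ as $t\to\infty$. For every open set $O$ with $V_i(O)<\infty$, there is an $i$-admissible pair $(\zeta,h)$ with $I(h)\le V_i(O)+\gamma$ whose trajectory enters $O$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) By Lemma \ref{track}, we can follow an orbit in $K_j$ from any starting point, at a cost bounded uniformly in $T$. Hence $V_{ij}<\infty$. The function $V_i$ is lower semicontinuous by definition, and each of its sublevel sets lies in some $\cC_M$ by Lemma \ref{apriori}.

(2) Follow the trajectory $\phi(\zeta_n,h_n)$ up to time $T_n$, starting from a point of $K_i$ nearest to $\zeta_n$. The additional control and the final error both tend to zero.

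(3) Let $\delta\in(0,1)$. Take an $i$-admissible pair $(\zeta,h)$ and a time $T$ such that $h$ is constant after $T$, $I(h)\le V_{ij}+\delta$, and $z=\phi_T(\zeta,h)$ satisfies $\dist(z,K_j)<\delta$. Take also a $j$-admissible pair $(\zeta',h')$ and a time $T'$ that are $\delta$-optimal, in the same sense, for $V_{jk}$ or for $V_j(x)$. By (H4), there are a point $z'\in K_j$ with $\|z'-z\|<\delta$ and arbitrarily large times $L$ with $\|\phi_L(z')-\zeta'\|<\delta$.

Starting from $z$, follow the orbit of $z'$ during a time $L$, and then the trajectory $\phi(\zeta',h')$ during a time $T'$. The total control is
\[
h+\theta_{-T-L}h'+g,\qquad g\in\cH[T,T+L+T'],\quad\|g\|_\cH\le C\delta^\vartheta.
\]
The endpoint lies within $C\delta$ of $\phi_{T'}(\zeta',h')$, and $C$ does not depend on $\delta$ or $L$. By (C1), $I(h+\theta_{-T-L}h')\to I(h)+I(h')$ as $L\to\infty$. Now let $\delta\to0$.

(4) The construction in (3), with $T=0$ and $h=0$, shows that the starting point in the definitions of $V_{ij}$ and $V_i(x)$ can be prescribed arbitrarily in $K_i$. This gives the second statement. For the first, arrive close to $K_j$ and then follow an orbit in $K_j$ forever, using Lemma \ref{track} with $T=\infty$.
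\end{proof}

Next, a uniformly small perturbation can only produce transitions of zero cost, however long it acts.

\begin{lemma}\label{free}
Given $M$, there is $\delta_0>0$ with the following property. Let $i,j\ge1$, and let $x$ be a solution on $[0,T]$ driven by $w$, with $x_0\in\cC_M$. If $[w]_{[0,T]}$, $\dist(x_0,K_i)$ and $\dist(x_T,K_j)$ are all at most $\delta_0$, then $V_{ij}=0$.
\end{lemma}

\begin{proof}
Fix $i$ and let $P=\{k\ge1:V_{ik}=0\}$, which contains $i$. Suppose that, for some $j\notin P$, there are solutions $x^n$ on $[0,T_n]$ for which the three quantities tend to zero. All their segments lie in one set $\cC_{M'}$.

Let $\gamma$ be less than a third of the distance between any two classes. Let $t_n$ be the last time at which $x^n_t$ is within $\gamma$ of $\bigcup_{k\in P}K_k$. Let $t_n'$ be the first later time at which it is within $\gamma$ of one of the other classes. By Lemma \ref{visit}, $t_n'-t_n$ is bounded. Passing to the limit with Lemma \ref{cont}, we find a piece of an orbit of $\phi$ that starts in $\cC_{M'}$ within $\gamma$ of some $K_k$, $k\in P$, and ends within $\gamma$ of some $K_{k'}$, $k'\notin P$.

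The same pair $(k,k')$ occurs along a sequence $\gamma\to0$. Lemma \ref{glue}(2) gives $V_{kk'}=0$. By Lemma \ref{glue}(3), $V_{ik'}=0$, a contradiction.
\end{proof}

The following proposition is the main deterministic result. The times $T_n$ are not assumed to be bounded.

\begin{proposition}\label{robust}
Let $x^n$ be solutions on $[0,T_n]$ driven by $w_n$. Let $h_n$ be controls with $I(h_n)\le s$ and $[w_n-h_n]_{[0,T_n]}\to0$. Suppose that either
\begin{itemize}
\item $i=0$ and $x^n_0=\eta$; or
\item $i\ge1$, $x^n_0\in\cC_M$, $\dist(x^n_0,K_i)\to0$ and $h_n\in\cH[0,\infty]$.
\end{itemize}
Then the following hold.
\begin{enumerate}
\item If $x^n_{T_n}\to x$, then $V_i(x)\le s$.
\item If $\dist(x^n_{T_n},K_j)\to0$ and $[h_n]_{[T_n,\infty)}\to0$, then $V_{ij}\le s$.
\end{enumerate}
\end{proposition}

\begin{proof}
All the segments lie in one set $\cC_{M'}$. We pass to subsequences freely. If $T_n\to T<\infty$, take a weak limit $h$ of $h_n$ and a limit $\zeta$ of $x_0^n$. The pair $(\zeta,h)$ is $i$-admissible, $I(h)\le s$, and $x^n_{T_n}\to\phi_T(\zeta,h)$ by Lemma \ref{cont} and equicontinuity. In case (2), $h$ is constant after $T$. Both claims follow. So assume that $T_n\to\infty$, and let $\delta_0$ be given by Lemma \ref{free} for $M'$.

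\smallskip
\emph{Step 1: splitting the controls.} Consider sequences $t_n^1,\dots,t_n^N$ in $[0,T_n]$ whose mutual distances tend to infinity, and such that $\theta_{t_n^k}h_n$ converges weakly to some $g_k$. By (C1), the controls $\theta_{-t_n^k}g_k$ are asymptotically orthogonal. Expanding $\|h_n-\sum_k\theta_{-t_n^k}g_k\|_\cH^2\ge0$ gives
\begin{equation}\label{bessel}
\sum_{k=1}^N I(g_k)\le s.
\end{equation}
Start with the two sequences $0$ and $T_n$. Suppose that there is a sequence $t_n\in[0,T_n]$, diverging from all those already chosen, with $[h_n]_{[t_n,t_n+1]}\ge\delta_0/2$. We then add it to the family. Its limit has norm at least $\delta_0/2$ by (C1), so \eqref{bessel} forces this procedure to stop.

Order the final family so that $0=t_n^1<\dots<t_n^N=T_n$. Since no sequence can be added, there is $L_0$ such that, for large $n$,
\begin{equation}\label{gap}
[h_n]_{[t,t+1]}<\delta_0/2\quad\text{whenever }t\in[0,T_n]\text{ and }\min_k|t-t_n^k|\ge L_0.
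\end{equation}

\emph{Step 2: the cost of each piece.} By Lemma \ref{cont}, $x^n(t_n^k+\cdot)$ converges locally uniformly to a solution $z^k$ driven by $g_k$, with segments in $\cC_{M'}$. It is defined for $t\ge0$ if $k=1$, for $t\le0$ if $k=N$, and on $\R$ otherwise. Recall that $[g_k]_{[t,t+1]}\to0$ as $|t|\to\infty$. By Lemma \ref{visit}, there are classes $i_k$ (for $k>1$) and $j_k$ (for $k<N$), and times $a_\nu^k\to-\infty$ and $b_\nu^k\to\infty$, such that
\[
\dist(z^k_{a_\nu^k},K_{i_k})\to0,\qquad\dist(z^k_{b_\nu^k},K_{j_k})\to0\qquad(\nu\to\infty).
\]
For $1<k<N$, truncate $g_k$ to $[a_\nu^k,b_\nu^k]$. By (C3) and Lemma \ref{glue}(2), $V_{i_kj_k}\le I(g_k)$.

The pair $(z_0^1,g_1)$ is $i$-admissible, and truncation at $b_\nu^1$ gives $V_{ij_1}\le I(g_1)$. In case (1), $z_0^N=x$, and truncation at $a_\nu^N$ gives $V_{i_N}(x)\le I(g_N)$. In case (2), $z^N_0\in K_j$ and $g_N$ is constant after $0$, so that $V_{i_Nj}\le I(g_N)$.

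\smallskip
\emph{Step 3: joining the pieces.} Fix $\nu$ large and then $n$ large. By \eqref{gap}, the restriction of $x^n$ to $[t_n^k+b_\nu^k,\ t_n^{k+1}+a_\nu^{k+1}]$ satisfies the hypotheses of Lemma \ref{free}. Hence $V_{j_ki_{k+1}}=0$ for $1\le k<N$. Both claims now follow from Lemma \ref{glue}(3) and \eqref{bessel}.
\end{proof}

\section{Stochastic equations with small noise}\label{s5}

Let $X$ be a solution starting from $\eta$, or a stationary solution. Let $\delta>0$ be less than a third of the distance between any two classes. For $1\le j\le l$ and integers $n\ge1$, define
\[
R_j^\delta(n)=\big\{\dist(X_n,K_j)\le\delta,\quad X_n\in\cC_{M_0},\quad\eps[B_{\le n}]_{[n-1,\infty)}\le\delta\big\}\in\cF_n.
\]
On this event we call $n$ a \emph{$\delta$-renewal} of class $j$. To treat the starting point in the same way, we let $R_0^\delta(0)$ be the whole probability space, and we let $R^\delta_0(n)$, $n\ge1$, and $R_j^\delta(0)$, $j\ge1$, be empty. All the estimates below are uniform in $n$. In their proofs we shift time so that $n$ becomes the origin.

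\subsection{Estimates between renewals}

\begin{lemma}\label{often}
Given $s,\delta>0$, there is an integer $T_1$ such that, for small $\eps$ and all $n\ge0$, the probability that none of $n+1,\dots,n+T_1$ is a $\delta$-renewal is at most $2e^{-s/\eps^2}$.
\end{lemma}

\begin{proof}
The variable $[B]_{[0,1]}$ has Gaussian tails. So, for a large constant $a$, we have $\eps[B]_{[k,k+1]}\le a(n-k)$ for all integers $k<n$, outside an event of probability $e^{-s/\eps^2}$. By \eqref{ap}, $X_n$ then lies in a set $\cC_M$ that does not depend on $n$ or $\eps$. For a stationary solution, we apply \eqref{ap} from time $n-t$ and use that $e^{-ct}\|X_{n-t}\|_\alpha\to0$ in probability.

Shift time. Let $\delta_1\le\min(1,\delta/2)$ and $T_1$ be chosen below. By Lemma \ref{gauss}, outside another event of probability $e^{-s/\eps^2}$, there is $h=\cM u$ with $I(h)\le s$ and $N_{-\infty,T_1}(u)\le\delta_1$. Then $\eps[B]_{[0,T_1]}\le\sqrt{2s}+1$. Hence $X_t\in\cC_{M'}$ for $t\le T_1$, where $M'$ does not depend on $\delta_1$ or $T_1$. Choose $L$ and $\delta_1$ so that Lemma \ref{visit} holds with $M'$, distance $\delta$ and noise level $2\delta_1$.

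If $T_1$ is large, then $[0,T_1]$ contains a subinterval, as long as we wish, on which the $L^2$ norm of $u$ is at most $\delta_1/2$. By (C6), we can therefore choose $T_1$, independently of $u$, so that $[h_{\le k}]_{[k-1,\infty)}\le\delta_1$ for $L$ consecutive integers $k\in[1,T_1]$. For these integers $\eps[B_{\le k}]_{[k-1,\infty)}\le2\delta_1$, and in particular $\eps[B]_{[k-1,k]}\le2\delta_1$. By Lemma \ref{visit}, one of them is a $\delta$-renewal.
\end{proof}

In the next two propositions $0\le i\le l$ and $1\le j\le l$. The case $i=0$ concerns only solutions starting from $\eta$. In that case $n=0$ and the conditioning is omitted.

\begin{proposition}\label{upper}
Let $\gamma>0$, let $F\subset\cC$ be closed and let $s<V_i(F)$. For every sufficiently small $\delta$, every integer $k\ge1$ and all small $\eps$, we have on $R_i^\delta(n)$
\begin{align}
\PP\big(R_j^\delta(n+k)\mid\cF_n\big)&\le e^{-(V_{ij}-\gamma)/\eps^2},\label{u1}\\
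\PP\big(X_t\in F\text{ for some }t\in[n,n+k]\mid\cF_n\big)&\le e^{-s/\eps^2}.\label{u2}
\end{align}
\end{proposition}

\begin{proof}
Let $i\ge1$. For \eqref{u1}, we may suppose that $s'=V_{ij}-\gamma>0$. By Proposition \ref{robust}(2), if $\delta$ is small, there is no solution $x$ on any interval $[0,T]$, with driver $w$ and $x_0\in\cC_{M_0}$, such that
\[
\dist(x_0,K_i)\le\delta,\quad\dist(x_T,K_j)\le\delta,\quad[w-h]_{[0,T]}\le2\delta,\quad[h]_{[T,\infty)}\le3\delta
\]
for some $h\in\cH[0,\infty]$ with $I(h)\le s'$.

Shift time and write $B_{\le k}=B_{\le0}+B_{(0,k]}$. At a renewal, $\eps[B_{\le0}]_{[0,\infty)}\le\delta$. By Lemma \ref{gauss}, with conditional probability at least $1-e^{-s'/\eps^2}$, there is $h\in\cH[0,\infty]$ with
\[
I(h)\le s',\qquad[\eps B_{\le k}-h]_{[0,\infty)}\le2\delta .
\]
If $k$ were a $\delta$-renewal of class $j$, we would also have $[h]_{[k,\infty)}\le3\delta$, which is impossible. This proves \eqref{u1}.

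The proof of \eqref{u2} is the same, with Proposition \ref{robust}(1). Here we use that the endpoints of the solutions involved lie in a compact set, so that a sequence of endpoints in $F$ has a limit point in $F$. For $i=0$, we apply Lemma \ref{gauss} with $a=-\infty$ directly to $B_{\le k}$.
\end{proof}

\begin{proposition}\label{lower}
Let $\gamma,\delta>0$, and let $O\subset\cC$ be open with $V_i(O)<\infty$. There are $\delta'\in(0,\delta]$ and an integer $T$ such that, for small $\eps$, we have on $R_i^{\delta'}(n)$
\begin{align}
\PP\Big(\bigcup_{1\le k\le T}R_j^\delta(n+k)\Bigm|\cF_n\Big)&\ge e^{-(V_{ij}+\gamma)/\eps^2},\label{l1}\\
\PP\Big(\int_n^{n+T}\1_O(X_t)\dd t\ge\delta'\Bigm|\cF_n\Big)&\ge e^{-(V_i(O)+\gamma)/\eps^2}.\label{l2}
\end{align}
\end{proposition}

\begin{proof}
Let $i\ge1$ and $\zeta\in K_i$. Take $h=\cM u$ as in Lemma \ref{glue}(4), with $I(h)\le V_{ij}+\gamma/2$. By (C4), $u$ vanishes on $(-\infty,0]$. Using (C1) and (C6), choose an integer $k$ so large that
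\[
\dist(\phi_k(\zeta,h),K_j)<\delta/2,\qquad[h_{\le k}]_{[k-1,\infty)}\le\delta/3,
\]
and that the right side of \eqref{ap} is less than $M_0$ for $t=k$, $w=h$ and $\|x_0\|_\alpha\le M_0$. By Lemma \ref{cont}, there is $\delta_\zeta\le\delta/3$ such that
\[
x_0\in\cC_{M_0},\quad\|x_0-\zeta\|\le2\delta_\zeta,\quad[w-h]_{[0,k]}\le2\delta_\zeta
\]
imply $x_k\in\cC_{M_0}$ and $\dist(x_k,K_j)\le\delta$. Cover $K_i$ by finitely many open balls with centres $\zeta$ and radii $\delta_\zeta$. Let $\delta'$ be the least radius and $T$ the largest of the corresponding integers $k$.

Shift time. At a $\delta'$-renewal of class $i$, we can select, in an $\cF_0$-measurable way, a centre $\zeta$ with $\|X_0-\zeta\|\le2\delta_\zeta$. By Lemma \ref{gauss}, the event $\{N_{0,k}(u\1_{(0,k]})\le\delta'\}$ has conditional probability at least $\frac12e^{-I(h)/\eps^2}$. On this event $[\eps B_{\le k}-h_{\le k}]_{[0,\infty)}\le2\delta'$, so $k$ is a $\delta$-renewal of class $j$. This proves \eqref{l1}.

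For \eqref{l2}, use the second control in Lemma \ref{glue}(4). Its trajectory stays in $O$ during a compact time interval of positive length, and by Lemma \ref{cont} so do all nearby solutions. For $i=0$, no covering is needed and we use Lemma \ref{gauss} with $a=-\infty$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The function $S_E$ has compact sublevel sets by Lemma \ref{glue}(1). We sample the process at a geometric time. Set $q=e^{-1/\eps^3}$ in case (1) and $q=e^{-\lambda/\eps^2}$ in case (2), and let
\[
a_n=q(1-q)^n,\qquad\nu^\eps=\sum_{n\ge0}a_n\int_n^{n+1}\PP(X_t\in\cdot\,)\dd t,\qquad\pi_j^\delta=\sum_{n\ge0}a_n\PP(R_j^\delta(n)).
\]
In case (1), $\nu^\eps$ is the stationary law. For fixed $k$ and small $\eps$, we have $a_{n+k}\le a_n\le2a_{n+k}$.

It suffices to prove the large deviation bounds along a subsequence of any given sequence $\eps\to0$. We may therefore assume that the limits
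\[
e_j^\delta=-\lim\eps^2\log\pi_j^\delta\in[0,\infty]
\]
exist for all $j$ and all small rational $\delta$. They increase as $\delta$ decreases, and we set $e_j=\sup_\delta e_j^\delta$. Since $\pi^\delta_0=q$, we have $e_0=\infty$ in case (1) and $e_0=\lambda$ in case (2).

\smallskip
\emph{Step 1: labels.} Fix $\delta$. Let $n'$ be the last integer in $[0,n]$ at which one of the events $R_j^\delta(n')$, $0\le j\le l$, occurs, and let $\ell(n)$ be the corresponding index $j$. For any $s>0$, Lemma \ref{often} provides $T_1$ such that
\begin{equation}\label{age}
\PP(n-n'>T_1)\le2e^{-s/\eps^2}.
\end{equation}
Hence $p_j=\sum_na_n\PP(\ell(n)=j)$ satisfies $\pi_j^\delta\le p_j\le C\pi_j^\delta+2e^{-s/\eps^2}$. As $s$ is arbitrary, $-\eps^2\log p_j\to e_j^\delta$. The $p_j$ add up to one, so $\min_je_j^\delta=0$ for every $\delta$. Thus $\min_{j\in E}e_j=0$.

\smallskip
\emph{Step 2: balance of fluxes.} Split $\{0,\dots,l\}$ into non-empty sets $P$ and $Q$, with $0\in P$. Define
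\[
J(P,Q)=\sum_{n\ge0}a_n\PP(\ell(n)\in P,\ \ell(n+1)\in Q),
\]
and define $J(Q,P)$ in the same way. Their difference is $\sum_na_n(f(n+1)-f(n))$, where $f(n)=\PP(\ell(n)\in Q)$ and $f(0)=0$. Summation by parts gives
\begin{equation}\label{flux}
J(P,Q)=J(Q,P)+\frac q{1-q}\sum_{j\in Q}p_j.
\end{equation}

Consider case (2). Fix $\gamma>0$ and take $\delta$ small. If $\ell(n)=i$ and $\ell(n+1)=j\ne i$, then $R_i^\delta(n')$ and $R_j^\delta(n+1)$ both occur. By \eqref{age} and \eqref{u1},
\[
J(P,Q)\le C\max_{i\in P,\,j\in Q}\pi_i^\delta\,e^{-(V_{ij}-\gamma)/\eps^2}+2e^{-s/\eps^2}.
\]
Conversely, let $i\in P$ and $j\in Q$. On $R_i^{\delta'}(n)\cap R_j^\delta(n+k)$, the label passes from $P$ to $Q$ at least once between times $n$ and $n+k$. By \eqref{l1},
\[
J(P,Q)\ge c\,\pi_i^{\delta'}e^{-(V_{ij}+\gamma)/\eps^2}.
\]
The same two bounds hold for $J(Q,P)$, with target classes in $P\setminus\{0\}$, since the label never returns to $0$. The last term of \eqref{flux} has exponent $\min_{j\in Q}(e_j^\delta+\lambda)$, which accounts for the edges of cost $V_{j0}=\lambda$.

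Insert these bounds in \eqref{flux} and use $e_i^{\delta'}\le e_i$. Letting $\eps\to0$, $s\to\infty$, $\delta\to0$ and $\gamma\to0$, in this order, we obtain
\begin{equation}\label{cut}
\min_{i\in P,\,j\in Q}(e_i+V_{ij})=\min_{i\in P,\,j\in Q}(e_j+V_{ji})
\end{equation}
for every partition of $E$ into non-empty sets $P$ and $Q$.

In case (1), the last term of \eqref{flux} is at most $2q$, and the transitions from the label $0$ contribute at most $p_0$. Both are negligible at every exponential order. So the same argument gives \eqref{cut} on $E=\{1,\dots,l\}$.

All the $e_j$, $j\in E$, are finite, since otherwise \eqref{cut} would fail for $Q=\{j:e_j=\infty\}$. Lemma \ref{tree} and Step 1 now give
\[
e_j=G_j-\min_{k\in E}G_k,\qquad j\in E.
\]

\emph{Step 3: large deviations of $\nu^\eps$.} Let $F$ be closed and let $s_i<V_i(F)$ for $i\in E$. By \eqref{age} and \eqref{u2}, for small $\delta$,
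\[
\nu^\eps(F)\le C\sum_{i\in E}\pi_i^\delta e^{-s_i/\eps^2}+2e^{-s/\eps^2},
\]
with an additional negligible term $p_0$ in case (1). Hence
\[
\limsup\eps^2\log\nu^\eps(F)\le-\min_{i\in E}(e_i+V_i(F))=-\inf_FS_E.
\]
Let $O$ be open and let $i\in E$ satisfy $V_i(O)<\infty$. By \eqref{l2},
\[
\nu^\eps(O)\ge c\,\pi_i^{\delta'}e^{-(V_i(O)+\gamma)/\eps^2}.
\]
Hence $\liminf\eps^2\log\nu^\eps(O)\ge-\inf_OS_E$. This proves case (1).

\smallskip
\emph{Step 4: from $\nu^\eps$ to $\mu^\eps$.} In case (2) we have $\mu^\eps\le C\nu^\eps$, which gives the upper bound. For the lower bound, take $0<\lambda'<\lambda$, and let $q'$ and $\nu'$ correspond to $\lambda'$. Then
\[
\nu'(O)\le e^{(\lambda-\lambda')/\eps^2}\mu^\eps(O)+(1-q')^{\lfloor t_\eps\rfloor}.
\]
The last term is negligible at every exponential order. The numbers $G_j$ depend continuously on $\lambda$, so we conclude by letting $\lambda'\to\lambda$.\qed

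\subsection{Proof of Theorem \ref{kramers}}

We begin with (1). We may suppose that $F\subset A$ and that $\gamma$ is small. In particular, $v_++2\gamma<V_i(F)$ and, under the first alternative, $v_++3\gamma<\Delta_i$. Set $t_\pm=e^{(v_\pm\pm\gamma)/\eps^2}$. Fix $\delta$ small enough for the applications of Proposition \ref{upper} below. Take $\delta'$ and $T$ from Proposition \ref{lower}, for $O=A^\circ$ and accuracy $\gamma/2$.

By Lemmas \ref{apriori} and \ref{cont}, there is an integer $n_0$ such that $R_i^{\delta'}(n_0)\cap\{\tau>n_0\}$ has probability tending to one. By Lemma \ref{often} and a union bound, there is $T_1$ such that, with probability tending to one, any $T_1$ consecutive positive integers up to $t_++T_1$ contain a $\delta'$-renewal.

Moreover, with probability tending to one, all the $\delta$-renewals in $[n_0,\tau\wedge t_+)$ are of class $i$. Under the second alternative this holds because the $\delta$-neighbourhoods of the other classes lie in $A$. Under the first, a renewal of another class would have to follow one of class $i$ within a time $T_1$. By \eqref{u1}, this has probability at most $Ct_+e^{-(\Delta_i-\gamma)/\eps^2}\to0$. Let $\Omega_\eps$ be the event on which all these properties hold.

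On $\Omega_\eps\cap\{\tau\le t_+\}$, the time $\tau$ comes at most $T_1$ after a renewal of class $i$. By \eqref{u2}, for a closed set $F'\subset A$, $s<V_i(F')$ and $t\le t_+$,
\begin{equation}\label{hit}
\PP(\Omega_\eps,\ \tau\le t,\ X_\tau\in F')\le t\,e^{-s/\eps^2}.
\end{equation}
Taking $F'=A$, $t=t_-$ and $s=v_--\gamma/2$ gives $\PP(\tau\le t_-)\to0$.

Next, let $n_{k+1}$ be the first $\delta'$-renewal of class $i$ at or after $n_k+T$, for $k\ge0$. These are stopping times. By \eqref{l2}, for $k\ge1$ and on $\{n_k<\infty\}$, the process enters $A$ during $[n_k,n_k+T]$ with conditional probability at least $\rho=e^{-(v_++\gamma/2)/\eps^2}$. On $\Omega_\eps\cap\{\tau>t_+\}$, the first $\lfloor ct_+\rfloor$ of these trials take place and fail. Thus
\[
\PP(\Omega_\eps,\ \tau>t_+)\le(1-\rho)^{\lfloor ct_+\rfloor}\to0.
\]
Finally, \eqref{hit} with $F'=F$, $t=t_+$ and $s=v_++2\gamma$ gives the statement on the hitting point.

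For (2), take $t_+=e^{\lambda/\eps^2}$ and $\lambda+2\gamma<\Delta_i$. As above, with probability tending to one, every time in $(n_0,t_+]$ comes at most $T_1$ after a renewal of class $i$. By \eqref{u2}, the expected time spent in $F$ on this event is at most $n_0+T_1t_+e^{-s/\eps^2}$, for some $s>0$. This is $o(t_+)$.\qed

\appendix
\renewcommand{\thesection}{A}
\section*{Appendix}
\setcounter{theorem}{0}
\setcounter{equation}{0}

The following lemma combines the Markov chain tree theorem with the uniqueness of max-balancing \cite{SS}. We include its short proof.

\begin{lemma}\label{tree}
Let the costs $V_{ij}$, $i\ne j$, be finite. A vector $e\in\R^E$ satisfies \eqref{cut} for every partition of $E$ into two non-empty sets if and only if $e_j-G_j$ does not depend on $j$.
\end{lemma}

\begin{proof}
Consider the Markov chain on $E$ with jump rates $e^{-\beta V_{ij}}$. By \cite[Chapter 6, Lemma 3.1]{FW}, its stationary mass at $j$ is proportional to the sum, over the spanning trees directed towards $j$, of the products of the rates along their edges. The stationary fluxes from $P$ to $Q$ and from $Q$ to $P$ are equal. Letting $\beta\to\infty$ shows that $G$ satisfies \eqref{cut}, and so does $G$ plus a constant.

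Conversely, let $e$ satisfy \eqref{cut}. Let $P$ be the set on which $e-G$ attains its maximum $a$, and suppose that its complement $Q$ is not empty. Then
\[
\min(e_i+V_{ij})=a+\min(G_i+V_{ij})=a+\min(G_j+V_{ji})>\min(e_j+V_{ji}),
\]
with all minima over $i\in P$ and $j\in Q$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Proposition \ref{effects}]
We identify an equilibrium with its constant segment. Set
\[
\Pi(h)=\int_{-\infty}^0e^v\dd h(v)=\int_{-\infty}^0e^v(h(0)-h(v))\dd v,\qquad\varsigma^2=\E\,\Pi(B)^2.
\]
The functional $\Pi$ has norm $\varsigma$ on $\cH$. By scaling, if $\mathrm dy=-\kappa y\dd t+\mathrm dh$, $y(0)=0$ and $h\in\cH[0,\infty]$, then
\begin{equation}\label{ou}
|y(t)|\le\varsigma\kappa^{-H}\|h\|_\cH .
\end{equation}

(1) Let $f$ be the odd function with $f(y)=\min(y,1-y)$ for $y\ge0$. For $\kappa>0$ and $z=(2\kappa)^{-1/2}$, set
\[
-U'(y)=f(y)\quad(y\le0),\qquad-U'(y)=\kappa zf(y/z)\quad(y\ge0).
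\]
The classes are $K_1=\{-1\}$, $K_2=\{z\}$ and $K_3=\{0\}$. The two wells have depths $1/4$ and $\kappa z^2/4=1/8$.

The control that moves the solution linearly from $-1$ to $0$ in unit time shows, by (C5), that $V_{13}\le C$ independently of $\kappa$. Also $V_{32}=0$ by Lemma \ref{glue}(2). Hence $G_2\le C$.

On $[z/2,\infty)$ the drift is $-\kappa(y-z)$. By \eqref{ou}, $V_2$ vanishes only on $K_2$, and
\[
\min(V_{21},V_{23})\ge\frac{z^2\kappa^{2H}}{8\varsigma^2}=\frac{\kappa^{2H-1}}{16\varsigma^2}.
\]
Every tree with root $1$ or $3$ contains an edge leaving $2$, so $G_1$ and $G_3$ satisfy the same lower bound. As $H\ne1/2$, we can choose $\kappa$ so that this bound exceeds $C$. Then $S_E$ vanishes only on $K_2$, and Theorem \ref{main} applies.

\smallskip
(2) For small $\kappa>0$, choose a Lipschitz function $f=-U'$ such that
\[
f(y)=-y\quad(y\le1),\qquad-y\le f(y)\le\kappa\quad(1\le y\le2),\qquad f(y)=2-y\quad(y\ge2),
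\]
with $f<0$ on $[1,1+\kappa)$ and $f>0$ on $(1+\kappa,2)$. The classes are $K_1=\{0\}$, $K_2=\{2\}$ and $K_3=\{1+\kappa\}$. Since $V_{32}=0$, we have $\Delta_1=V_{12}$. Take $a=1+2\kappa$.

The control of least norm with $\Pi(h)=1$ is $h_*(t)=\varsigma^{-2}\E[(B(t)-B(0))\Pi(B)]$, and $\|h_*\|_\cH=1/\varsigma$. Use the controls $(1+3\kappa)h_*^{[-T,\infty]}$, started at time $-T$, and let $T\to\infty$. Since $f(y)\ge-y$ everywhere, comparison with the linear equation and (C3) give
\begin{equation}\label{cross}
V_1(\{x:x(0)>a\})\le\frac{(1+3\kappa)^2}{2\varsigma^2}.
\end{equation}

We now bound $V_{12}$ from below. For $t>0$ and $H<1/2$,
\[
\dot h_*(t)=\frac H{\varsigma^2}\int_{-\infty}^0e^v\big((t-v)^{2H-1}-t^{2H-1}\big)\dd v<0 .
\]
Set $c_*=\min(1/2,-h_*(1)/2)>0$, and suppose that $\kappa\le c_*/2$. Let a $1$-admissible control $h$ drive a solution $x$ above $3/2$. Shift time so that $x$ first reaches $1$ at time $0$. Then $\Pi(h)=1$, and therefore
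\[
\|h\|_\cH^2=\varsigma^{-2}+\rho^2,\qquad\rho=\|h-h_*\|_\cH.
\]
Suppose that $\rho<\rho_0=\min(c_*/2,c_*/(2\varsigma))$. For $0\le t\le1$, and as long as $x$ stays non-negative, we have $x(t)\le1+\kappa+\rho+h_*(t)$. Hence $x$ reaches $1-c_*$ at some time $t_1\le1$, without having exceeded $3/2$. After $t_1$, and as long as $x\le1$,
\[
x(t)=e^{-(t-t_1)}(1-c_*)+\int_{t_1}^te^{-(t-v)}\dd h(v)\le1-c_*+2\varsigma\rho<1,
\]
because $h_*$ is decreasing. So $x$ never returns to $1$, a contradiction. Thus $V_{12}\ge(\varsigma^{-2}+\rho_0^2)/2$. The constant $\rho_0$ does not depend on $\kappa$, so this bound exceeds \eqref{cross} when $\kappa$ is small.
\end{proof}

\end{document}
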